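# Constant Q-curvature metrics in positive conformal classes: uniqueness in dimension three, non-uniqueness in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed three-manifold with positive Yamabe invariant and positive Q-curvature, we prove a sharp Poincaré inequality for the Paneitz operator. We deduce that the conformal metric of constant Q-curvature is unique up to scaling, unless the manifold is conformally the round sphere, and that it is the extremal of the Paneitz–Sobolev inequality. No Einstein metric is assumed to exist. We also show that uniqueness fails in dimension four.

## 1. Introduction

All manifolds are smooth, closed and connected. On $(M^n,g)$ put $J=R/(2n-2)$ and $A=(\mathrm{Ric}-Jg)/(n-2)$. The Q-curvature and the Paneitz operator are
$$Q=-\Delta J-2|A|^2+\tfrac n2J^2,\qquad P=\Delta^2+\operatorname{div}\big((4A-(n-2)Jg)\nabla\,\cdot\,\big)+\tfrac{n-4}2Q .$$

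Call a conformal class **positive** if its Yamabe invariant $Y$ is positive and it contains a metric with $Q>0$. Every positive class contains a metric of constant Q-curvature, by work of Chang–Yang, Gursky, Gursky–Malchiodi and Hang–Yang; see the survey [HY5]. We ask whether this metric is unique up to scaling when the class is not that of the round sphere.

### Previous results

* For $n\ge5$ uniqueness fails (Bettiol–Piccione–Sire [BPS]).
* Uniqueness holds if the class contains an Einstein metric (Vétois [V]). The extensions by Case [C] and Wu [W] also assume an Einstein metric. For $n=3$ this covers only the classes of spherical space forms.
* For $n=3$, Hang and Yang [HY2, HY3] proved compactness of the set of normalized solutions.
* For $n=3$, the supremum of $\mathrm{Vol}^{1/3}\int Q$ over the conformal class was known to be finite and attained for the round sphere [YZ], Berger spheres [HY1], and metrics near the round one [HY4]. Hang and Yang tied this property to the sign of the second eigenvalue of $P$ and to their conditions NN and P; see [HY4] and [HY5, §4].
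* For $n=4$, uniqueness follows from convexity if $P\ge0$, $\ker P=\mathbb R$ and $\int Q\le0$ [CY]. This excludes positive classes. For the related $\sigma_2$-Yamabe problem in dimension four, Gursky and Streets [GS2] proved uniqueness.

To my knowledge, the question was open for general positive classes in dimensions three and four. We settle both cases.

### New results

**Theorem A.** *Let $(M^3,g)$ have $Y>0$ and $Q\ge Q_0$ for a constant $Q_0>0$. Then every smooth $\phi$ with $\int\phi=0$ satisfies*
$$\mathcal P(\phi):=\int\phi\,\big(P+\tfrac12Q\big)\phi\ \ge\ 4Q_0\int\phi^2 .$$
*If equality holds for some $\phi\ne0$, then $(M,g)$ is a round sphere.*

**Theorem B.** *Let $[g]$ be a positive conformal class on $M^3$, not conformally diffeomorphic to the round sphere.*

1. *Up to scaling, $[g]$ contains exactly one metric $\hat g$ of constant Q-curvature.*
2. *The second eigenvalue of $P_g$ is positive. Moreover, $\int vP_gv>0$ for every nonzero $v\in H^2$ that vanishes somewhere. This is condition P of Hang and Yang.*
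3. *For every $\tilde g\in[g]$,*
$$\mathrm{Vol}(\tilde g)^{1/3}\int Q_{\tilde g}\,dV_{\tilde g}\le \mathrm{Vol}(\hat g)^{1/3}\int Q_{\hat g}\,dV_{\hat g},$$
*with equality only if $\tilde g$ is a constant multiple of $\hat g$.*

**Theorem C.** *There is a positive conformal class on $\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$ containing two non-isometric metrics with $Q\equiv1$.*

Thus three is the only dimension $n\geq 3$ in which uniqueness holds in all non-spherical positive classes.

### Method

The starting point is an idea of Gursky and Streets [GS1]. They show that the second variation of the normalized Liouville energy along their geodesics is the deficit in Andrews' sharp Poincaré inequality. That inequality is proved by applying Bochner's formula to the potential $\Delta^{-1}\phi$ and completing squares. It degenerates only along conformal dilations of the sphere.

Theorem A is a fourth-order inequality of this kind. Andrews' hypothesis $\mathrm{Ric}>0$ is not available, and we replace it by three weighted forms of $Q\ge Q_0$ and the Bianchi identity. A degree argument then takes the place of geodesics. For Theorem C we perturb the degenerate direction, namely dilation along a long neck, until the second variation becomes negative.

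Notation introduced inside a proof is local to its section.

## 2. Preliminaries in dimension three

For $n=3$ and $u>0$,
$$P_{u^{-4}g}\,\phi=u^7P_g(u\phi),\qquad P_gu=-\tfrac12Q_{u^{-4}g}\,u^{-7}.\tag{1}$$

Assume $Y>0$ and $Q>0$. Let $G_p>0$ be the Green's function of $-8\Delta+R$ with pole $p$. We use two results of Hang and Yang ([HY2, HY3]; see also [HY5, §4]).

**(H1)** In the sense of distributions,
$$P(G_p^{-1})=-256\pi^2\delta_p+G_p^{-1}\,|\mathrm{Ric}_{G_p^4g}|_g^2,$$
and the last term is integrable.

**(H2)** $\ker P=0$. Unless $(M,g)$ is conformally the round sphere, the Green's function of $P$ is strictly negative on all of $M\times M$, including the diagonal.

The Green's function of $P$ is continuous, because $p\mapsto\delta_p$ is continuous into $H^{-2}$.

The next lemma adapts an argument that M. Li [L] gave for $n\ge5$.

**Lemma 1.** *If $Y>0$ and $Q>0$, then $R\ge0$.*

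*Proof.* Put $H_p=(256\pi^2G_p)^{-1}$. By (H1), $PH_p=-\delta_p+\Gamma_p$ with $\Gamma_p\ge0$. Pairing with the constant $1$ gives
$$\int\Gamma_p=1-\tfrac12\int H_pQ\le\theta<1$$
uniformly in $p$. So the positivity-preserving operator $\Gamma^*k=\int k(p)\Gamma_p\,dp$ has norm at most $\theta$ on $L^1$. Set
$$k=\sum_{j\ge0}(\Gamma^*)^j(Q/2)\ge0,\qquad v=\int k(p)H_p\,dp .$$
Then $Pv=-k+\Gamma^*k=-Q/2=P1$, so $v\equiv1$ by (H2).

Away from $p$, the equation for $G_p$ reads
$$8\Delta H_p+RH_p=16|\nabla H_p|^2/H_p\ge0 .$$
Since $H_p$ is Lipschitz, $8\Delta H_p+RH_p\ge0$ holds on all of $M$ in the sense of distributions. Integrating against $k(p)$ gives $R=8\Delta v+Rv\ge0$. ∎

## 3. Proof of Theorem A

Scale so that $Q_0=15/8$, the value on the unit sphere. Put $x=R/6$ and $E=\mathrm{Ric}-2xg$. Then $E$ is trace-free, and $\operatorname{div}E=\nabla x$ by the Bianchi identity. The definitions become
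$$Q=-\tfrac32\Delta x+\tfrac{15}8x^2-2|E|^2,\qquad 
\mathcal P(\phi)=\int(\Delta\phi)^2-\tfrac x2|\nabla\phi|^2-4E(\nabla\phi,\nabla\phi).$$
The hypothesis $Q\ge15/8$ says
$$|E|^2-\tfrac{15}{16}(x^2-1)+\tfrac34\Delta x\le0.\tag{2}$$
At a minimum point of $x$ this gives $x^2\ge1$. By Lemma 1, $x\ge1$ everywhere. Define
$$t=1/x,\qquad h=1-t^2\in[0,1),\qquad q=\nabla\log x .$$

Solve $\Delta\psi=-3\phi$, and write
$$X=\nabla\phi,\quad \nabla^2\phi=S-fg,\qquad Z=\nabla\psi,\quad\nabla^2\psi=\Sigma-\phi g,$$
where $S$ and $\Sigma$ are trace-free and $f=-\Delta\phi/3$. We will use that
$$|Ba|^2\le\tfrac23|B|^2|a|^2\tag{3}$$
for every trace-free symmetric $B$ and every vector $a$.

### Integral relations

The following six functions have integral zero:
$$\begin{aligned}
N_1&=|S|^2+2x|X|^2+E(X,X)-6f^2,\\
N_2&=|\Sigma|^2+2x|Z|^2+E(Z,Z)-6\phi^2,\\
N_3&=t|X|^2-3tf\phi-t\phi\,X\cdot q,\\
N_4&=X\cdot Z-3\phi^2,\\
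N_5&=h(X\cdot Z-3\phi^2)+2t^2\phi\,Z\cdot q,\\
N_6&=tE(X,Z)+\phi\,Z\cdot q+t\phi\langle E,\Sigma\rangle-t\phi E(Z,q).
\end{aligned}$$
For $N_1$ and $N_2$ this is Bochner's formula applied to $\phi$ and $\psi$. The functions $N_3,\dots,N_6$ are the divergences of $t\phi X$, $\phi Z$, $h\phi Z$ and $t\phi EZ$.

Now multiply (2) by $t|X|^2$, $t|Z|^2$ and $t^2\phi^2$ in turn, and integrate the term with $\Delta x$ by parts. This shows that the following three functions have nonpositive integral:
$$\begin{aligned}
W_1&=t|E|^2|X|^2-\tfrac{15}{16}xh|X|^2+\tfrac34|q|^2|X|^2-\tfrac32S(X,q)+\tfrac32f\,X\cdot q,\\
W_2&=t|E|^2|Z|^2-\tfrac{15}{16}xh|Z|^2+\tfrac34|q|^2|Z|^2-\tfrac32\Sigma(Z,q)+\tfrac32\phi\,Z\cdot q,\\
W_3&=t^2|E|^2\phi^2-\tfrac{15}{16}h\phi^2+\tfrac32t|q|^2\phi^2-\tfrac32t\phi\,X\cdot q .
\end{aligned}$$

### Step 1: eliminating the Hessian of $\phi$

Add $\frac43N_1+\frac23N_3+\frac89W_1$ to the integrand $9f^2-\frac x2|X|^2-4E(X,X)$ of $\mathcal P$. Since $xh=x-t$, the result is
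$$\begin{aligned}
&\tfrac32t|X|^2+\Big[\tfrac43x|X|^2-\tfrac83E(X,X)+\tfrac89t|E|^2|X|^2\Big]\\
&+\Big[\tfrac43|S|^2-\tfrac43S(X,q)+\tfrac23|q|^2|X|^2\Big]\\
&+f^2+\tfrac43f\,X\cdot q-2tf\phi-\tfrac23t\phi\,X\cdot q .
\end{aligned}$$
By (3), the first bracket is at least $\frac43t|xX-EX|^2$. The second is at least $(\frac23-\frac29)|q|^2|X|^2\ge\frac49(X\cdot q)^2$. Adding $\frac49(X\cdot q)^2$ to the last line gives
$$\big(f+\tfrac23X\cdot q-t\phi\big)^2-t^2\phi^2+\tfrac23t\phi\,X\cdot q .$$
Hence $\mathcal P(\phi)\ge\int I_0$, where
$$I_0=\tfrac32t|X|^2+\tfrac43t|xX-EX|^2-t^2\phi^2+\tfrac23t\phi\,X\cdot q .$$

### Step 2: bringing in the potential

It follows that $\mathcal P(\phi)-\frac{15}2\int\phi^2\ge\int I$, where
$$I=I_0-\tfrac{15}2\phi^2+\tfrac{17}{12}N_2-\tfrac{17}3N_4-\tfrac5{24}N_5+\tfrac54N_6+\tfrac13W_2+\tfrac43W_3 .$$
Put
$$U=t^{1/2}X,\qquad V=x^{1/2}Z,\qquad e=tE,\qquad p=t^{1/2}q,\qquad \xi=U-V .$$
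Three groups of terms in $I$ simplify:

* The terms in $\phi^2$ not involving $e$ or $p$ have total coefficient $-(1-h)-\frac{15}2-\frac{17}2+17+\frac58h-\frac54h=\frac38h$.
* The coefficient of $\phi\,U\cdot p$ is $\frac23-2=-\frac43$.
* The coefficient of $\phi\,V\cdot p$ is $-\frac5{12}(1-h)+\frac54+\frac12=\frac43+\frac5{12}h$.

Therefore $I=I_1+I_2+I_3+\frac38h\phi^2$, with
$$\begin{aligned}
I_1={}&\tfrac{17}{12}|\Sigma|^2+\tfrac43|\phi e|^2+\tfrac14|p|^2|V|^2+\tfrac54\langle\phi e,\Sigma\rangle-\tfrac12\Sigma(V,p)-\tfrac54\phi\, e(V,p),\\
I_2={}&2|\phi p|^2-\phi p\cdot\big(\tfrac43\xi-\tfrac5{12}hV\big),\\
I_3={}&\tfrac32|U|^2+\tfrac43x^2|U-eU|^2+\tfrac{17}6|V|^2-\tfrac{17}3U\cdot V+\tfrac{17}{12}e(V,V)+\tfrac54e(U,V)\\
&+\tfrac13|e|^2|V|^2-\tfrac5{16}h|V|^2-\tfrac5{24}h\,U\cdot V .
\end{aligned}$$

### Step 3: pointwise positivity

Let $\Theta$ be the trace-free symmetric part of $V\otimes p$. Then
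$$|\Theta|^2=\tfrac12|V|^2|p|^2+\tfrac16(V\cdot p)^2\le\tfrac23|V|^2|p|^2 .$$
So $I_1$ is at least the quadratic form in $(\Sigma,\phi e,\Theta)$ with matrix
$$\frac1{24}\begin{pmatrix}34&15&-6\\15&32&-15\\-6&-15&9\end{pmatrix}.$$
The leading minors of the integer matrix are $34$, $863$ and $1665$. Hence $I_1\ge c|\Sigma|^2$ for an absolute constant $c>0$.

Completing the square in $\phi p$ gives
$$I_2\ge-\tfrac29|\xi|^2+\tfrac5{36}h\,\xi\cdot V-\tfrac{25}{1152}h^2|V|^2 .$$

In $I_3$ use (3) and the inequality $x^2|U-eU|^2\ge2(U-eU)\cdot V-(1-h)|V|^2$. This gives
$$I_3\ge\tfrac32|\xi|^2-\tfrac{17}{12}\,eV\cdot\xi+\tfrac12|eV|^2+\tfrac{13}{16}h|V|^2-\tfrac5{24}h\,\xi\cdot V .$$
Since $\frac12|eV|^2-\frac{17}{12}eV\cdot\xi\ge-\frac{289}{288}|\xi|^2$, we get
$$I_2+I_3\ge\tfrac{79}{288}|\xi|^2-\tfrac5{72}h\,\xi\cdot V+\big(\tfrac{13}{16}h-\tfrac{25}{1152}h^2\big)|V|^2\ge\tfrac15|\xi|^2+\tfrac34h|V|^2 .$$
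The last step uses $h^2\le h$ and $2h\,\xi\cdot V\le|\xi|^2+h|V|^2$. Altogether,
$$\mathcal P(\phi)-\tfrac{15}2\int\phi^2\ \ge\ \int c|\Sigma|^2+\tfrac15|\xi|^2+\tfrac34h|V|^2+\tfrac38h\phi^2\ \ge\ 0 .$$

If equality holds, then $\Sigma=0$, $X=xZ$ and $hZ=0$. At each point either $x=1$ or $Z=0$, so $X=Z$. Hence $\nabla^2\phi=-\phi g$. If $\phi\neq0$, Obata's theorem [O] shows that $(M,g)$ is the unit sphere. ∎

## 4. Proof of Theorem B

The statements are conformally invariant by (1), so we may assume $Q_g>0$. By (H2), $\mathcal K=-P^{-1}$ has a continuous kernel $K$ with $0<a\le K\le b$ for some constants $a,b$.

**Part 1.** If $u^{-4}g$ has constant Q-curvature $c$, then $u=\frac c2\mathcal K(u^{-7})$, so $c>0$. After scaling to $c=2$, such metrics correspond to the positive continuous fixed points of
$$\Phi(u)=\mathcal K(u^{-7}).$$
These fixed points are smooth by elliptic regularity. We count them by Leray–Schauder degree, which Hang and Yang used for existence.

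For $s\in[0,1]$ let $\Phi_s(u)=\mathcal K(u^{-7s})$. Suppose $u=\Phi_s(u)$ and put $m=\int u^{-7s}$. Then $am\le u\le bm$, and therefore
$$b^{-7s}\,\mathrm{Vol}(g)\le m^{1+7s}\le a^{-7s}\,\mathrm{Vol}(g).$$
So for large $\Lambda$, all positive fixed points of all the $\Phi_s$ lie in
$$\Omega=\{u\in C^0(M):\Lambda^{-1}<u<\Lambda\}.$$
The homotopy is compact on $\overline\Omega$, and $\Phi_0$ is a constant map with value in $\Omega$. Hence $\deg(\mathrm{id}-\Phi,\Omega,0)=1$.

Let $u$ be a fixed point of $\Phi$ and let $\hat g=u^{-4}g$. By (1),
$$D\Phi(u)(u\phi)=7P_g^{-1}(u^{-7}\phi)=7u\,P_{\hat g}^{-1}\phi .$$
Since $Q_{\hat g}=2$, the operator $P_{\hat g}$ has eigenvalue $-1$ on constants. By Theorem A, all its other eigenvalues are strictly greater than $8-1=7$. So the eigenvalues of $D\Phi(u)$ lie in $\{-7\}\cup(0,1)$.

None of them lies in $[1,\infty)$. Thus every fixed point is isolated and has index $+1$. Since the degree is $1$, there is exactly one fixed point.

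**Part 2.** Let $\mathcal E(v,w)=\int vP_gw$, extended to $H^2$, and write $\mathcal E(v)=\mathcal E(v,v)$. By (1) and the spectrum of $P_{\hat g}$ found above, $\mathcal E$ is positive definite on a subspace of codimension one. So the second eigenvalue of $P_g$ is positive.

Suppose $v\ne0$, $v(p)=0$ and $\mathcal E(v)\le0$. The function $K_p=K(p,\cdot)$ lies in $H^2$ and satisfies
$$\mathcal E(K_p,v)=-v(p)=0,\qquad \mathcal E(K_p)=-K(p,p)<0 .$$
Then $\mathcal E\le0$ on the two-dimensional span of $v$ and $K_p$, a contradiction.

**Part 3.** We follow [HY1]. For $\tilde g=u^{-4}g$,
$$\mathrm{Vol}(\tilde g)^{1/3}\int Q_{\tilde g}\,dV_{\tilde g}=-2\,\mathcal E(u)\,\|u^{-1}\|_{L^6}^2 .$$
This is positive at $u=1$. Take a maximizing sequence $u_i>0$ with $\|u_i\|_{L^2}=1$ and $\mathcal E(u_i)<0$. It is bounded in $H^2$ by Gårding's inequality.

A subsequence converges weakly in $H^2$, and uniformly, to some $u\ge0$ with $u\ne0$ and $\mathcal E(u)\le0$. By Part 2, $u>0$ everywhere. So $u$ is a maximizer, by weak lower semicontinuity of $\mathcal E$. Every maximizer is smooth and gives a metric of constant Q-curvature, which is a multiple of $\hat g$ by Part 1. ∎

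## 5. Proof of Theorem C

For $n=4$ we have $P_{e^{2u}g}=e^{-4u}P_g$ and $Q_{e^{2u}g}=e^{-4u}(P_gu+Q_g)$. Put $\kappa=\int Q$. Metrics of constant Q-curvature correspond to critical points of
$$\mathrm{II}(u)=\int uPu+2\int Qu-\tfrac\kappa2\log\int e^{4u}.$$

We use the following facts; see [HY5, §2]. Suppose $Y>0$ and $0<\kappa<16\pi^2$. Then $P\ge0$ and $\ker P=\mathbb R$ [G]. By Adams' inequality, $\mathrm{II}$ is coercive modulo constants and has a smooth minimizer [CY]. The same direct method gives a minimizer among the functions invariant under a compact group of isometries. By symmetric criticality, this is also a smooth critical point.

In the metric given by a global minimizer, the second variation yields
$$\int\phi P\phi\ge4Q\int\phi^2\quad\text{whenever}\quad\int\phi=0.\tag{4}$$
It therefore suffices to find such a class containing a symmetric metric with $Q\equiv1$ that violates (4).

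### 5.1 Caps

For a smooth function $f$ on $[0,\infty)$ put
$$F=1-f,\qquad R=6+2f+f'',\qquad V=4+\tfrac13(4f-f'').$$
Call $f$ a *profile* if:

* $f=e^{-2r}$ on $[0,1]$;
* either $f=e^{-2r}$ for all large $r$, or $f=0$ for all large $r$;
* $0<F\le2$, $R>0$ and $V\ge3$ on $(0,\infty)$.

Let $\sigma_1,\sigma_2,\sigma_3$ be a left-invariant orthonormal coframe on the unit $S^3$, and set
$$g=F^{-1}dr^2+F\sigma_3^2+\sigma_1^2+\sigma_2^2 .$$
This metric closes up smoothly at $r=0$, where the Hopf fibres collapse. Indeed, for $r\le1$ the metric $e^{-2r}g$ is the Fubini–Study metric near a projective line.

The volume form is $dr\,dV_{S^3}$. The Ricci eigenvalues are $\frac12f''$ (radial), $\frac12f''+2F$, and $4-2F$ (twice). So the scalar curvature is $R$, and the formula $6Q=-\Delta R+R^2-3|\mathrm{Ric}|^2$ gives
$$6Q=-(FR')'+6f''-\tfrac12(f'')^2+10ff''-32f^2.\tag{5}$$
For $u=u(r)$,
$$Pu=-\big(\mathcal L(Fu')\big)',\qquad\text{where }\ \mathcal Ly=-Fy''+Vy .$$
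Since $F,V>0$, the operator $\mathcal L$ obeys the maximum principle. Put
$$m_0(r)=\int_0^rQ\,dr,\qquad \alpha=\tfrac14m_0(\infty).$$

For the model profile $f=e^{-2r}$ we have $V=4$, $Q=8e^{-4r}$, $\alpha=\frac12$ and $\mathcal L(F/2)=m_0$. The homogeneous equation then has the solutions
$$y_+=e^{2r}-1,\qquad y_-=y_+\int_r^\infty y_+^{-2}=O(e^{-2r}),\qquad y_+'y_--y_+y_-'=1 .$$

For any profile, the functions $F/2+ay_+$ on $[0,1]$ continue to solutions of $\mathcal Ly=m_0$ on $[0,\infty)$. The continuation of $y_+$ as a homogeneous solution is increasing and convex, hence unbounded. For large $r$, the equation has a bounded particular solution and a decaying homogeneous solution. So exactly one value of $a$ gives a bounded solution, which we call $y_0$.

Define $u_0(r)=\int_0^ry_0/F$. Then $u_0'=\alpha+O(e^{-2r})$. If $\alpha<\frac12$, the following quantity is finite:
$$\mathcal V:=1+4\int_0^\infty(u_0'-\alpha)e^{4u_0}\,dr=\lim_{\rho\to\infty}\Big(e^{4u_0(\rho)}-4\alpha\int_0^\rho e^{4u_0}\,dr\Big).\tag{6}$$

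**Lemma 2.** *There is a compactly supported profile with $0<\alpha<\frac12$ and $\mathcal V<0$.*

*Proof.* Fix $k\in C_c^\infty(1,2)$ with $\int k=-1$. Write $s=e^{-2r}$, and take $f=s+\eta k$ with $\eta>0$ small. In the integral of (5), the term linear in $\eta$ is $\eta(-16+80-64)\int sk=0$. Thus
$$\alpha=\tfrac12-\tfrac{\eta^2}{24}\int\Big(\tfrac12(k'')^2+10(k')^2+32k^2\Big).\tag{7}$$

The solution $y_0$ depends smoothly on $\eta$. For $r\ge2$ it has the form
$$y_0=\tfrac12F+(\alpha-\tfrac12)+\mu(\eta)\,y_-,\qquad\mu(0)=0 .$$
Let a dot denote $\partial_\eta$ at $\eta=0$. Differentiating $\mathcal Ly_0=m_0$ and (5) gives
$$-(1-s)\dot y_0''+4\dot y_0=\dot m_0+2sk-\tfrac16(1-s)(4k-k''),\tag{8}$$
$$6\dot Q=-\big(12sk+(1-s)(2k'+k''')\big)'+6k''+6sk''-24sk .$$
Integrating by parts,
$$6\int e^{2r}\dot Q=24\int k-24\int e^{2r}k+24\int e^{2r}k-24\int k=0 .$$
By (7), $\dot m_0$ has compact support. Hence $\int e^{2r}\dot m_0=0$ as well.

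Multiply (8) by $e^{2r}$ and integrate over $(0,\infty)$. The left side becomes $[y_+'\dot y_0-y_+\dot y_0']_0^\infty=\dot\mu$. So
$$\dot\mu=\big(2+\tfrac23\big)\int k=-\tfrac83 .$$

For $r\ge2$ we have
$$u_0'-\alpha=(\alpha-\tfrac12)(F^{-1}-1)+\mu\,y_-/F,\qquad y_-/F\ge\tfrac14e^{-2r}.$$
So $u_0'-\alpha\le-\frac12\eta e^{-2r}$ there, for small $\eta$. Also $|u_0'-\alpha|\le C\eta e^{-2r}$ on $[0,\infty)$, so $u_0=\alpha r+O(\eta)$ uniformly. By (7), $2-4\alpha$ is a positive multiple of $\eta^2$. Therefore
$$\mathcal V\le1+C\eta-\eta\int_2^\infty e^{-(2-4\alpha)r}dr\longrightarrow-\infty\qquad(\eta\to0^+).$$
Fix $\eta$ with $0<\alpha<\frac12$ and $\mathcal V<0$.

It remains to cut off $f$. Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. For large $\ell$, the function $f_\ell=(1-\chi(r-\ell))f$ is a profile. Denote its data by $\mathcal L_\ell,\alpha_\ell,y_\ell,u_\ell,\mathcal V_\ell$.

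The function $f_\ell$ and each of its derivatives are $O(e^{-2r})$, uniformly in $\ell$. It follows that $\alpha_\ell\to\alpha$, and that $\mathcal L_\ell(y_\ell-y_0)\to0$ uniformly. By the maximum principle, $y_\ell\to y_0$ uniformly. On $[0,1]$ the difference is a multiple of $y_+$, so $u_\ell'\to u_0'$ uniformly too.

Moreover, $\mathcal L_\ell(y_\ell-\alpha_\ell)=O(e^{-2r})$ uniformly. Fix $\gamma\in(4\alpha,2)$. Comparison with $Ce^{-\gamma r}$ on a fixed half-line gives $|u_\ell'-\alpha_\ell|\le Ce^{-\gamma r}$. By dominated convergence, $\mathcal V_\ell\to\mathcal V<0$. ∎

### 5.2 Doubling the cap

Fix the profile of Lemma 2, and choose $r_1$ with $\operatorname{supp}f\subset[0,r_1]$. For $T>r_1$, double the region $\{r\le T\}$ across $r=T$. This gives a smooth metric $g_T$ on $\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$ with $R>0$ and $\kappa=16\pi^2\alpha\in(0,8\pi^2)$.

Minimize $\mathrm{II}$ among functions invariant under the left translations of $S^3$ and the reflection $r\mapsto 2T-r$. After adding a constant, we obtain $u=u(r)$, even about $T$, with
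$$Pu+Q=e^{4u}.$$
We show that $e^{2u}g_T$ violates (4) when $T$ is large. Below, $c$ and $C$ are positive constants independent of $T$. Put
$$y=Fu',\qquad m(r)=\int_0^re^{4u},\qquad\varepsilon=e^{4u(0)},\qquad\delta(r)=\varepsilon e^{4\alpha r}.$$
Integrating the equation gives
$$\mathcal Ly=m_0-m,\qquad y(0)=y(T)=0,\qquad m(T)=4\alpha .$$

**Step 1: $\varepsilon\to0$ as $T\to\infty$.** The function $\beta=\sqrt r\,e^{-r}$ satisfies
$$\mathcal L\beta=\Big(V-F+\frac Fr+\frac F{4r^2}\Big)\beta>0,$$
and $\mathcal L\beta\ge c$ on $(0,r_1]$. We have $\mathcal Ly\ge m_0-4\alpha$, and the right side is bounded and vanishes for $r\ge r_1$. Hence $y\ge-C\beta$.

Since $\beta/F$ is integrable on $(0,\infty)$, it follows that $u\ge u(0)-C$ on $[0,T]$. So $4\alpha=m(T)\ge c\,\varepsilon T$.

**Step 2: comparison with the cap.** The function $z=y_0-y$ satisfies $\mathcal Lz=m\ge0$ and $z(0)=0$. Also $z(T)=y_0(T)>0$ for large $T$. Hence $z\ge0$, and so
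$$e^{4u}\le\varepsilon e^{4u_0}\le C\delta,\qquad m\le C\delta .$$
Taking $r=T$ gives $\delta(T)\ge c$.

Because $\alpha<\frac12$, there is a constant $C_0>0$ with $\mathcal L(e^{4\alpha r}+C_0)\ge ce^{4\alpha r}$. Comparison gives $z\le C\delta$ on $[0,T]$, and then $z\le C\varepsilon\beta$ on $[0,1]$. Thus $0\le\int_0^rz/F\le C\delta(r)$. We conclude that on $[0,T]$,
$$y=\alpha+O(e^{-2r}+\delta),\qquad e^{4u}=\varepsilon e^{4u_0}+O(\delta^2).\tag{9}$$

**Step 3: a negative direction.** Fix $\theta\in(\frac12,1-\alpha)$ and define $\rho$ by $\delta(\rho)=\varepsilon^\theta$. Then $\rho\to\infty$. Also $T-\rho\to\infty$, since $\delta(T)\ge c$. Both $\delta(\rho)$ and $e^{-2\rho}=\varepsilon^{(1-\theta)/(2\alpha)}$ are $o(\sqrt\varepsilon)$.

On $[r_1,T]$ we have $y=u'$ and
$$y''=4(y-\alpha)+m,\qquad y'''-4y'=e^{4u},\qquad y''''-4y''=4e^{4u}y.\tag{10}$$
By (9), (10) and interpolation, the functions $y-\alpha$, $y'$, $y''$ and $e^{4u}$ are all $o(\sqrt\varepsilon)$ on $[\rho-1,\rho]$.

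Define $\phi=\alpha+\chi(r-\rho)(y-\alpha)$ on $[0,T]$, and extend it oddly across $T$. This function is smooth, is constant on each cap, and has mean zero with respect to $e^{2u}g_T$. For this metric, the left side of (4) minus the right side equals
$$4\pi^2\int_0^T\Big((\phi'')^2+4(\phi')^2-4e^{4u}\phi^2\Big)dr .$$

The part of this integral over $[0,\rho]$ is
$$-4\alpha^2\int_0^\rho e^{4u}+o(\varepsilon).$$
On $[\rho,T]$ we have $\phi=y$. Integrating by parts, and using (10) and $y(T)=y''(T)=0$, the part over $[\rho,T]$ is
$$\big(ye^{4u}-y'y''\big)(\rho)=\alpha e^{4u(\rho)}+o(\varepsilon).$$
By (9) and (6), the sum of the two parts is
$$\alpha\varepsilon\Big(e^{4u_0(\rho)}-4\alpha\int_0^\rho e^{4u_0}\Big)+o(\varepsilon)=\varepsilon\big(\alpha\mathcal V+o(1)\big),$$
which is negative for large $T$.

So $e^{2u}g_T$ has $Q\equiv1$ and violates (4). A global minimizer of $\mathrm{II}$ in the same class, scaled to have $Q\equiv1$, satisfies (4). The two metrics are therefore not isometric. ∎
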